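\documentclass{article}

\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\noindent\underline{{\sc #1:}}\par\nopagebreak\smallskip\noindent}
\newcommand{\pf}{\noindent\textbf{Proof:}\quad}

\begin{document}

\title{Concentrating profiles and global weak solutions of the\\
compressible Navier-Stokes equations for $\gamma>6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
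\maketitle

\begin{abstract}
Global weak solutions of the three-dimensional isentropic compressible
Navier-Stokes equations are constructed for all data of finite energy and every
adiabatic exponent $\gamma>6/5$. The theory of Lions and of Feireisl, Novotn\'y
and Petzeltov\'a requires $\gamma>3/2$, which leaves out diatomic gases such as
air ($\gamma=7/5$). The obstacle is the lack of compactness of a critical Sobolev
embedding. Following the method of S. Jaffard and G. Koch, we isolate the large
dyadic coefficients which cause it. We then use the pressure to show that they
cannot persist in time.
\end{abstract}

\bigskip

This article concerns the existence of global solutions, for large data, of
\begin{equation}\label{ns}
\begin{array}{c}
\partial_t\rho+\dv(\rho u)=0\ ,\\[4pt]
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma
=\mu\Delta u+(\lambda+\mu)\nabla\dv u
\end{array}
\end{equation}
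in a smooth bounded domain $\Omega\subset\R^3$, with $u=0$ on $\partial\Omega$.
The viscosities are constants with $\mu>0$ and $3\lambda+2\mu\geq0$. The initial
density $\rho_0\geq 0$ and momentum $q_0$ are only assumed to have finite energy:
\begin{equation}\label{data}
q_0=0\ \textrm{ on }\{\rho_0=0\}\ ,\qquad
E_0:=\int_\Omega\Big(\frac{|q_0|^2}{2\rho_0}+\frac{\rho_0^\gamma}{\gamma-1}\Big)
<\infty\ .
\end{equation}

P.-L. Lions \cite{lions} constructed global weak solutions for $\gamma\geq9/5$.
Feireisl, Novotn\'y and Petzeltov\'a \cite{fnp} extended this to $\gamma>3/2$,
which covers monatomic gases. Existence for $\gamma\leq3/2$, and above all for
the diatomic exponent $7/5$, is a well-known open problem. Smaller exponents have
been reached under spherical or axial symmetry (Jiang and Zhang \cite{jz1,jz2}),
and for steady or two-dimensional flows (see Plotnikov and Weigant
\cite{pw1,pw2}). For general three-dimensional flows, Hu \cite{hu1,hu2} has shown
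that the kinetic energy can concentrate only on a small exceptional set. To our
knowledge the existence theorem itself has remained at $\gamma>3/2$.

The source of the restriction is easy to describe. The energy bounds $u$ in
$L^2_tH^1_x$ and $\rho u$ in $L^\infty_tL_x^{2\gamma/(\gamma+1)}$. To take limits
in $\rho u\otimes u$, one wants $\rho u$ to be compact in $L^2_tH^{-1}_x$. When
$\gamma=3/2$ this brings in the critical embedding
$L^{6/5}\hookrightarrow\dot H^{-1}$, whose compactness is destroyed by
``profiles''
\begin{equation}\label{profile}
\rho_n=\frac{1}{r_n^2}\,\varrho\Big(\frac{x-x_n(t)}{r_n}\Big)\ ,\qquad
u_n=\frac{1}{r_n^{1/2}}\,U\Big(\frac{x-x_n(t)}{r_n}\Big)\ ,\qquad r_n\to0\ .
\end{equation}
These small, dense, fast lumps of gas have kinetic energy of order one. They
respect the energy bounds for every $\gamma\leq3/2$.

Defects of compactness of this kind were described by G\'erard \cite{gerard}, and
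in non-Hilbertian spaces by Jaffard \cite{jaffard} and Koch \cite{koch}. The
method of the last two papers is to expand in wavelets normalized by the critical
scaling, and to extract and count the large coefficients. The remainder is bounded
in a strong norm and has uniformly small coefficients, so by interpolation it is
small in the norm of interest. We apply this scheme to the density. The additional
step is to show that, for solutions of (\ref{ns}), the extracted part is small as
well.

A {\em finite energy weak solution} on $(0,T)$ is a pair $\rho\geq0$,
$u\in L^2(0,T;H^1_0(\Omega))$ with the following properties. The functions $\rho$
and $\rho u$ are weakly continuous on $[0,T]$ in $L^\gamma$ and
$L^{2\gamma/(\gamma+1)}$ respectively, with initial values $\rho_0$ and $q_0$. The
momentum equation holds in $\cD'((0,T)\times\Omega)$. After extension by zero, the
continuity equation and its renormalized forms
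\begin{equation}\label{ren}
\partial_tB(\rho)+\dv(B(\rho)u)=\big(B(\rho)-\rho B'(\rho)\big)\dv u
\end{equation}
hold in $\cD'((0,T)\times\R^3)$, for all $B\in C^1[0,\infty)$ which are eventually
constant. Finally, for almost every $t$,
$$
\int_\Omega\Big(\frac{\rho|u|^2}{2}+\frac{\rho^\gamma}{\gamma-1}\Big)(t)
+\int_0^t\!\!\int_\Omega\big(\mu|\nabla u|^2+(\lambda+\mu)|\dv u|^2\big)\leq E_0\ .
$$

\begin{thm}\label{thm:a}
Let $\gamma>6/5$ and $T>0$. For all data satisfying (\ref{data}), the system
(\ref{ns}) has a finite energy weak solution on $(0,T)$.
\end{thm}

In view of \cite{fnp}, we assume from now on that $6/5<\gamma\leq3/2$. We set
$$
\e:=\frac{5\gamma-6}{10}\in\Big(0,\frac3{20}\Big]\ ,\qquad s_0:=1-\frac\e4\ .
$$
For $d>0$ let $I_d:=(d,T-d)$ and
$\Omega_d:=\{x\in\Omega\ |\ \mathrm{dist}(x,\partial\Omega)>d\}$, and define
$$
N_s(d):=\big\|\one_{\Omega_d}\,\rho\,(1+|u|)\big\|_{L^2(I_d;\dot H^{-s}(\R^3))}\ .
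$$
Theorem \ref{thm:a} rests on the following a priori estimate, which places the
momentum strictly on the compact side of the critical embedding.

\begin{thm}\label{thm:b}
Let $E\geq1$. Suppose that $\rho\geq0$, $u$, $p\geq\rho^\gamma$ and a matrix field
$S$ satisfy
\begin{equation}\label{gen}
\partial_t\rho+\dv(\rho u)=0\ ,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\dv S
\end{equation}
in $\cD'((0,T)\times\Omega)$, and that
\begin{equation}\label{energy}
\mathop{\mathrm{ess\,sup}}_{0<t<T}\int_\Omega(\rho+p+\rho|u|^2)
+\int_0^T\!\!\int_\Omega|S|^2\leq E\ .
\end{equation}
If $\sup_{d>0}dN_1(d)$ is finite, then
\begin{equation}\label{main}
N_s(d)\leq C/d\qquad\textrm{for all }d>0\textrm{ and }s\in[s_0,1]\ ,
\end{equation}
where $C$ depends only on $\gamma$, $\Omega$, $T$ and $E$.
\end{thm}

The proof goes roughly as follows. A ball of radius $r$ carries a large
coefficient if its mass exceeds $r^{1+\e}$. The continuity equation bounds the
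number of balls which do so at some moment of a short time interval. We build a
convex function whose Hessian, on each of these balls, is either large in all
directions or very large in one. When the momentum equation is tested with its
gradient, the first alternative detects the kinetic energy and the second detects
the pressure. The resulting bound on the momentum in the extracted balls is fed
back into the count, and an iteration gives (\ref{main}).

Several ideas here are borrowed. Testing a positive stress tensor against the
Hessian of a convex function with controlled determinant is the basis of Serre's
compensated integrability \cite{serre}. Test functions such as $\nabla|x-x_0|$
give Morrey-type bounds in the steady problem, see for example \cite{bn}. Our
convex function is obtained by Perron's method from extremal second differences,
like those in Oberman's schemes \cite{oberman}, and its size is estimated in the
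manner of Alexandrov. Once (\ref{main}) is known, the passage to the limit uses
the effective viscous flux of \cite{lions} and the oscillation estimate of
\cite{fnp}. We give that part in full, because the published arguments use
$\gamma>3/2$ in several places.

\section{Preliminaries}

We write $X\lesssim Y$ for $X\leq CY$, and $X\simeq Y$ if also $Y\lesssim X$. In
the proof of Theorem \ref{thm:b}, $C$ depends only on $\gamma,\Omega,T,E$.

Since the density is non-negative, local averages can take the place of wavelet
coefficients. Fix $\zeta\in C_c^\infty(B(0,2))$ with $0\leq\zeta\leq1$ and
$\zeta=1$ on $B(0,1)$. For $r\in2^{\Z}$ and $z\in r\Z^3$ with
$B(z,2r)\subset\Omega$, let $\zeta_z(x):=\zeta((x-z)/r)$ and
$$
m_z(t):=\int\zeta_z^2\rho\ ,\qquad
P_z(t):=\int\zeta_z\,\rho\,(1+|u|)\ ,\qquad
e_z(t):=\int_{B(z,2r)}\rho\,(1+|u|)^2\ .
$$
The coefficient which is invariant under the scaling (\ref{profile}) is $m_z/r$.
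Under (\ref{gen}) and (\ref{energy}), $m_z$ is absolutely continuous, and for
almost every $t$ we have
\begin{equation}\label{basic}
m_z\leq P_z\ ,\qquad |m_z'|\lesssim\frac{P_z}{r}\ ,\qquad
P_z^2\leq m_ze_z\ ,\qquad \sum_z(P_z+e_z)\lesssim1\ .
\end{equation}
The last two inequalities give the interpolation estimate for the small
coefficients: for any $m>0$,
\begin{equation}\label{interp}
\frac1r\sum_{z\,:\,m_z\leq m}P_z^2\lesssim\frac mr\ .
\end{equation}
Sums of this type control negative Sobolev norms.

\begin{lemma}\label{lem:riesz}
For $0\leq f\in L^1(\R^3)$, $s\in[s_0,1]$ and $r_0\in2^\Z$,
$$
\|f\|_{\dot H^{-s}}^2\lesssim r_0^{2s-3}\|f\|_{L^1}^2
+\sum_{r\in2^\Z,\ r\leq r_0}r^{2s-3}\sum_{z\in r\Z^3}\Big(\int_{B(z,r)}f\Big)^2\ .
$$
\end{lemma}

\pf The left side is comparable to $\iint f(x)f(y)|x-y|^{2s-3}\,dx\,dy$. Pairs
with $|x-y|>r_0$ give the first term. If $r/2<|x-y|\leq r$, then $x\in B(z,r)$ and
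$y\in B(z',r)$ for some $z,z'\in r\Z^3$ with $|z-z'|\leq3r$, and we apply the
Cauchy-Schwarz inequality. \hfill$\Box$

\medskip
The next lemma provides the test functions. It is proved in the Appendix.

\begin{lemma}\label{lem:weight}
Let $r>0$ and $1\leq G\leq A$, let $Z\subset\R^3$ be finite, and set
$V:=A^2Gr^3\,\#Z$. There exist $\psi\in C_c^\infty(\R^3)$ and a compactly
supported Lipschitz function $g\geq|\nabla\psi|$ such that the following hold,
with absolute constants:
\begin{enumerate}
\item The matrix $H:=\mathrm{Id}+D^2\psi$ is non-negative on $\R^3$.
\item $\|D^2\psi\|_{L^2}^2\lesssim AV$, \ $\|\nabla g\|_{L^2}^2\lesssim V$ \ and \
$\|g\|_{L^\infty}^3\lesssim V$.
\item For each $z\in Z$ there are numbers $a_z\geq b_z\geq0$ with
$\tr H\gtrsim a_z$ and $H\gtrsim b_z\mathrm{Id}$ on $B(z,2r)$, such that
\begin{equation}\label{alt}
a_z^2\geq A^2/2\qquad\textrm{or}\qquad a_zb_z\geq AG/2\ .
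\end{equation}
\end{enumerate}
\end{lemma}

We also need three known results, which are used only to deduce Theorem
\ref{thm:a} from Theorem \ref{thm:b}. The first is the existence theorem for a
pressure of fast growth (see \cite{fe02}, and Chapter 7 of \cite{fe04} or
\cite{ns}).

\begin{prop}\label{prop:exist}
Let $\delta>0$, and suppose that (\ref{data}) holds and $\rho_0\in L^6$. Then
(\ref{ns}), with the pressure $\rho^\gamma$ replaced by
$\rho^\gamma+\delta\rho^6$, has a finite energy weak solution on $(0,T)$. Here
$\delta\rho^6/5$ is added to the energy density on both sides of the energy
inequality.
\end{prop}

For the second, fix $\alpha\in(3,\infty)$ so large that $s_1:=1-3/\alpha>s_0$.
Define $\beta\in(1,2)$ by $1/\beta=1/2+1/\alpha$, so that
$W^{1,\beta}(\R^3)\hookrightarrow H^{s_1}(\R^3)$. On $\R^3$ let
$\cA:=\nabla\Delta^{-1}$, $R_{ij}:=\partial_i\partial_j\Delta^{-1}$ and
$$
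\cC_i[u,\xi]:=\sum_j\big(u_jR_{ij}\xi-R_{ij}(u_j\xi)\big)\ .
$$

\begin{prop}[Commutator estimate \cite{bc,cm}]\label{prop:comm}
We have
$$\|\cC[u,\xi]\|_{W^{1,\beta}(\R^3)}\leq C_\alpha\|u\|_{H^1(\R^3)}\|\xi\|_{L^\alpha(\R^3)}\ .$$
\end{prop}

\begin{prop}[DiPerna-Lions \cite{dl}]\label{prop:dl}
Let $u\in L^2(0,T;H^1_0(\Omega))$, $\xi\in L^\infty((0,T)\times\Omega)$ and
$f\in L^2((0,T)\times\Omega)$, all extended by zero, satisfy
\begin{equation}\label{transport}
\partial_t\xi+\dv(\xi u)=f\qquad\textrm{in }\cD'((0,T)\times\R^3)\ .
\end{equation}
Then the spatial mollifications $\xi^\eta$ satisfy (\ref{transport}) with
right-hand sides $f_\eta$ which tend to $f$ in $L^2_tL^\beta_x$. Moreover
$\xi\in C([0,T];L^1)$, and for $B\in C^1$,
$$
\partial_tB(\xi)+\dv(B(\xi)u)=\big(B(\xi)-\xi B'(\xi)\big)\dv u+B'(\xi)f\ .
$$
\end{prop}

\section{Main Results}

We prove Theorem \ref{thm:b} in the first two subsections and Theorem \ref{thm:a}
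in the third.

\subsection{Extraction of the large coefficients}

Fix $0<d\leq d_0:=\min\{1,T/4\}$ and a dyadic $r\leq\min\{r_*,d/8\}$. The constant
$r_*=r_*(\gamma,E)\leq1$ will be chosen in a moment. From now on $z$ ranges over
$r\Z^3\cap\Omega_d$, so that $B(z,2r)\subset\Omega_{3d/4}$. The momentum carried by
the balls of mass greater than $m$ is
$$
\cP(m):=\sum_z\int_{I_d}P_z(t)\,\one_{\{m_z(t)>m\}}\,dt\ .
$$
Set $M_z:=\int_{B(z,2r)}\rho$, $\ p_z:=\int_{B(z,2r)}p$ and
$k_z:=\int_{B(z,2r)}\rho|u|^2$. By Jensen's inequality,
\begin{equation}\label{jensen}
E\geq p_z\geq c_1M_z^\gamma\,r^{3-3\gamma}\ ,\qquad c_1:=(32\pi/3)^{1-\gamma}\ .
\end{equation}
With $c_0:=c_1/E$, define
$$
\Pi(m):=c_0m^\gamma r^{3-3\gamma}\ ,\qquad A(m):=m^{1/5}r^{-4/5}\ ,\qquad
G(m):=\Pi(m)A(m)\ .
$$
Since $2\gamma-12/5=4\e$, for every $\kappa$ we have
\begin{equation}\label{G}
G(r^{1+\kappa})=c_0\,r^{-4\e+\kappa(\gamma+1/5)}\ .
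\end{equation}
As $7/5<\gamma+1/5\leq17/10$, this gives
$c_0r^{-3\e/5}\leq G(r^{1+2\e})\leq r^{-2\e}$. We choose $r_*$ so that
$c_0r_*^{-3\e/5}\geq1$, which is possible because $\gamma>6/5$. Then $G(m)\geq1$
for all $m\geq r^{1+2\e}$. Finally, put
$$
Y(m):=\frac{G(m)}{\sqrt m}\,\cP(m)\ ,\qquad D:=\frac1d+N_1(d/2)\geq1\ .
$$

\begin{prop}\label{prop:rec}
For $m\geq r^{1+2\e}$ we have $\ Y(m)\lesssim D\,\big(1+\sqrt{Y(m/2)}\,\big)$.
\end{prop}

\pf We may assume that $\cP(m)>0$. Then $m\leq E$, and (\ref{jensen}) gives
$\Pi(m)\leq1$. Omitting the argument $m$, we therefore have
$1\leq G\leq A\lesssim r^{-4/5}$.

\step{Counting the extracted balls}
Divide $I_d$ into $\lceil A^{1/2}\rceil$ intervals $J_l$ of equal length $\tau$.
Then $\tau\simeq A^{-1/2}\gtrsim r$. Let
$$
Z_l:=\{z\ |\ m_z(t)>m\textrm{ for some }t\in J_l\}\ .
$$
We claim that for each $z\in Z_l$,
$$
\int_{J_l}P_z\,\one_{\{m_z>m/2\}}\,dt\gtrsim mr\ .
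$$
If $m_z>m/2$ throughout $J_l$, this follows from $P_z\geq m_z$ and $\tau\gtrsim r$.
Otherwise there is an open subinterval on which $m_z>m/2$ and across which $m_z$
changes by at least $m/2$. The claim then follows from $|m_z'|\lesssim P_z/r$.
Summing, we obtain $\sum_l\#Z_l\lesssim\cP(m/2)/(mr)$.

Apply Lemma \ref{lem:weight} to each $Z_l$ to get $\psi_l$, $g_l$, $H_l$, $V_l$ and
the numbers $a_{z,l}$, $b_{z,l}$. Set $\cV:=\tau\sum_lV_l$. Since
$A^{5/2}r^2=\sqrt m$,
\begin{equation}\label{vol}
A\cV\lesssim A^{1/2}\cdot A^2Gr^3\cdot\frac{\cP(m/2)}{mr}
=\frac{G}{\sqrt m}\,\cP(m/2)\lesssim Y(m/2)\ .
\end{equation}

\step{The test function}
Let $J_l^*$ be the interval concentric with $J_l$ of length $3\tau$. Choose
$\eta_l\in C_c^\infty(J_l^*)$ equal to $1$ on $J_l$, with $|\eta_l'|\lesssim1/\tau$.
Choose $\chi\in C_c^\infty(I_{d/2}\times\Omega_{d/2})$ equal to $1$ on
$I_{3d/4}\times\Omega_{3d/4}$, with $|\nabla_{t,x}\chi|\lesssim1/d$. All of these
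take values in $[0,1]$. Write $\sigma:=\rho u\otimes u+p\,\mathrm{Id}$ and test the
momentum equation with $\chi\sum_l\eta_l\nabla\psi_l$. Since
$D^2\psi_l=H_l-\mathrm{Id}$ and $|\nabla\psi_l|\leq g_l$, we find
\begin{equation}\label{tested}
\begin{split}
\sum_l\iint\chi\eta_l\,\sigma:H_l\ \leq\ &\sum_l\iint\chi\eta_l\tr\sigma\\
&+\sum_l\iint\eta_l|\nabla_{t,x}\chi|\,\big(|\sigma|+|S|+\rho|u|\big)\,g_l\\
&+\sum_l\iint\chi\eta_l|S||D^2\psi_l|+\sum_l\iint\chi|\eta_l'|\,\rho|u|\,g_l\\
=:\ &I+II+III+IV\ .
\end{split}
\end{equation}

\step{Estimate of the left side}
The quantity $\sigma:H_l=\rho\,u\cdot H_lu+p\tr H_l$ is non-negative, and the balls
$B(z,2r)$ have bounded overlap. So the left side of (\ref{tested}) is at least a
constant times
$$
\sum_l\sum_{z\in Z_l}\int_{J_l}\big(a_{z,l}\,p_z+b_{z,l}\,k_z\big)\,dt\ .
$$
Consider a time $t\in J_l$ at which $m_z>m$, and write $a=a_{z,l}$, $b=b_{z,l}$.
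Since $M_z\geq m_z>m\geq r^3$, (\ref{jensen}) gives both $p_z\geq\Pi m_z/m$ and
$p_z\gtrsim M_z$. The latter implies $e_z\lesssim p_z+k_z$.

In the first case of (\ref{alt}), we use $m_z>m$ and $e_z\lesssim1$ to get
$$
ap_z\gtrsim G\,\frac{m_z}{m}\gtrsim G\Big(\frac{m_ze_z}{m}\Big)^{1/2}\ .
$$
In the second case, $ap_z+bk_z$ dominates both $ap_z$ and $b(p_z+k_z)$, so
$$
ap_z+bk_z\geq\big(ab\,p_z(p_z+k_z)\big)^{1/2}
\gtrsim\Big(AG\,\Pi\,\frac{m_ze_z}{m}\Big)^{1/2}
=G\Big(\frac{m_ze_z}{m}\Big)^{1/2}\ .
$$
As $m_ze_z\geq P_z^2$, the left side of (\ref{tested}) is $\gtrsim Y(m)$.

\step{Estimates of I and II}
The intervals $J_l^*$ have bounded overlap, so $I\lesssim1$. For the same reason,
if $h\in L^2(0,T)$ is extended by zero and $c_l\geq0$, then
\begin{equation}\label{cs}
\sum_lc_l\int_{J_l^*}|h|\,dt\lesssim\|h\|_{L^2}\Big(\tau\sum_lc_l^2\Big)^{1/2}\ .
\end{equation}
Taking $h=\int_\Omega(|\sigma|+|S|+\rho|u|)\,dx$ and $c_l=\|g_l\|_{L^\infty}$, we get
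$$
II\lesssim\frac1d\Big(\tau\sum_lV_l^{2/3}\Big)^{1/2}\lesssim\frac1d\,(1+\cV)^{1/2}\ .
$$

\step{Estimates of III and IV}
With $h=\|S\|_{L^2(\Omega)}$ and $c_l=\|D^2\psi_l\|_{L^2}$, inequality (\ref{cs})
gives $III\lesssim(A\cV)^{1/2}$. With
$h=\one_{I_{d/2}}\|\one_{\Omega_{d/2}}\rho(1+|u|)\|_{\dot H^{-1}}$ and
$c_l=\|\nabla g_l\|_{L^2}$, it gives
$$
IV\lesssim\tau^{-1}N_1(d/2)\,\cV^{1/2}\lesssim N_1(d/2)\,(A\cV)^{1/2}\ .
$$
Altogether $Y(m)\lesssim D(1+(A\cV)^{1/2})$, and (\ref{vol}) completes the proof.
\hfill$\Box$

\subsection{Iteration and proof of (\ref{main})}

Let $m^i:=2^ir^{1+2\e}$ and $Y_i:=Y(m^i)$ for $i\geq0$ (here $i$ is an index). By
Proposition \ref{prop:rec} and Young's inequality,
$$
Y_i\leq2^{-1/\e}\,Y_{i-1}+CD^2\qquad(i\geq1)\ .
$$
Since $\cP\lesssim1$ by (\ref{basic}), we have
$Y_0\lesssim r^{-2\e}r^{-1/2-\e}\leq r^{-1}$. Let $i_*$ be the least integer with
$2^{i_*}\geq r^{-\e}$. Then $2^{-i/\e}\leq r$ for $i\geq i_*$, and so
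$$
Y_i\lesssim D^2\quad\textrm{for all }i\geq i_*\ ,\qquad\textrm{while}\qquad
r^{1+\e}\leq m^{i_*}<2r^{1+\e}\ .
$$
We use (\ref{interp}) for the balls with $m_z\leq m^{i_*}$. For those with
$m^i<m_z\leq2m^i$ and $i\geq i_*$, we use $P_z\lesssim\sqrt{m^i}$. This gives
$$
\frac1r\sum_z\int_{I_d}P_z^2\,dt
\lesssim r^\e+\sum_{i\geq i_*}\frac{\sqrt{m^i}}{r}\,\cP(m^i)
=r^\e+\sum_{i\geq i_*}\frac{m^i}{r\,G(m^i)}\,Y_i\ .
$$
The factors $m^i/(rG(m^i))$ decrease geometrically. By (\ref{G}) with $\kappa=\e$
we have $G(m^{i_*})\geq c_0$, so the first factor is $\lesssim r^\e$. Therefore
\begin{equation}\label{scale}
\frac1r\sum_{z\in r\Z^3\cap\Omega_d}\int_{I_d}P_z^2\,dt
\lesssim r^\e\big(d^{-2}+N_1(d/2)^2\big)\ .
\end{equation}

Now let $0<\theta\leq\min\{r_*,1/8\}$ and take a dyadic
$r_0\in(\theta d/2,\theta d]$. Apply Lemma \ref{lem:riesz} to
$f=\one_{\Omega_{2d}}\rho(1+|u|)$. Only points $z\in\Omega_d$ contribute, and
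$\int_{B(z,r)}f\leq P_z$. For $s\in[s_0,1]$ we have $r^{2s-3}\leq r^{-1-\e/2}$, so
summing (\ref{scale}) over $r\leq r_0$ yields
\begin{equation}\label{close}
N_s(2d)^2\leq C(\theta d)^{-2}+C\theta^{\e/2}\big(d^{-2}+N_1(d/2)^2\big)\ ,
\qquad0<d\leq d_0\ ,
\end{equation}
with $C$ independent of $\theta$. The number $X:=\sup_{d\leq2d_0}d^2N_1(d)^2$ is
finite by hypothesis. Taking $s=1$ and multiplying by $4d^2$, we get
$X\leq8C\theta^{-2}+16C\theta^{\e/2}X$. We fix $\theta$ so that
$16C\theta^{\e/2}\leq1/2$, and obtain $X\lesssim1$. Inserting this in
(\ref{close}) proves (\ref{main}) for $d\leq2d_0$. The remaining values follow
because $N_s$ is non-increasing in $d$ and vanishes for $d\geq T/2$. Theorem
\ref{thm:b} is proved. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:a}}\label{sec:limit}

In this subsection constants may also depend on the viscosities and on cut-off
functions. They do not depend on the indices $n$ and $k$. We pass to subsequences
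without relabeling, and a bar denotes a weak limit as $n\to\infty$.

\step{Step 1 (approximate solutions)}
Let $(\rho_n,u_n)$ be given by Proposition \ref{prop:exist} with $\delta_n=n^{-12}$
and the data $\rho_{0,n}=\min\{\rho_0,n\}$, $q_{0,n}=\rho_{0,n}q_0/\rho_0$. These
data converge to $(\rho_0,q_0)$ in $L^\gamma\times L^{2\gamma/(\gamma+1)}$, and
their energies converge to $E_0$. Hence (\ref{gen}) and (\ref{energy}) hold, with
$E$ independent of $n$, for
$$
p_n=\rho_n^\gamma+\delta_n\rho_n^6\ ,\qquad
S_n=\mu\nabla u_n+(\lambda+\mu)(\dv u_n)\,\mathrm{Id}\ .
$$
For each $n$ we have
$\rho_n(1+|u_n|)\in L^\infty_tL^{12/7}_x\subset L^\infty_t\dot H^{-1}_x$, so Theorem
\ref{thm:b} applies. Since $\|\,|v|\,\|_{H^{s_0}}\lesssim\|v\|_{H^{s_0}}$, it gives
\begin{equation}\label{trace}
\int_{I_d}\!\int_{\Omega_d}\rho_n(1+|u_n|)\,|v|\lesssim
\frac1d\,\|v\|_{L^2_tH^{s_0}_x}\qquad\textrm{for all }v\textrm{ and }d\ .
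\end{equation}

By the energy bounds and the equations, $u_n\rightharpoonup u$ in $L^2_tH^1_x$, and
$\rho_n$ and $\rho_nu_n$ converge weakly in $L^\gamma$ and
$L^{2\gamma/(\gamma+1)}$, uniformly on $[0,T]$. Call the first limit $\rho$. As
$L^\gamma(\Omega)$ is compactly embedded in $H^{-1}(\Omega)$, the second limit is
$\rho u$. So $(\rho,u)$ takes the initial data and solves the continuity equation.
By weak lower semicontinuity it satisfies the energy inequality, as well as
(\ref{main}) and (\ref{trace}).

\step{Step 2 (the convective term)}
Suppose that $v_n\rightharpoonup v$ in $L^2_tH^{s_1}_x$, with supports in a fixed
compact subset of $(0,T)\times\Omega$. Then
\begin{equation}\label{pair}
\iint\rho_nu_n\cdot v_n\longrightarrow\iint\rho u\cdot v\ .
\end{equation}
Indeed, mollify $v_n$ and $v$ in space at a small scale $\eta$. By (\ref{trace})
this changes the integrals by $O(\eta^{s_1-s_0})$, uniformly in $n$. For fixed
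$\eta$ the mollifier can be moved onto $\rho_nu_n$, which then converges strongly
in $L^2_{t,x}$. This proves (\ref{pair}). In particular,
$\rho_nu_n\otimes u_n\to\rho u\otimes u$ in $\cD'((0,T)\times\Omega)$.

\step{Step 3 (integrability of the pressure)}
Fix a smooth concave non-decreasing function $T_1$ with $T_1(y)=y$ for $y\leq1$ and
$T_1(y)=2$ for $y\geq3$, and let $T_k(y):=kT_1(y/k)$. The function
$B_k:=(1+T_k)^{1/\alpha}-1$ is concave, and
$0\leq B_k-yB_k'\leq B_k\leq y^{1/\alpha}$. Thus $\xi=B_k(\rho_n)$ is bounded in
$L^\infty_tL^\alpha_x$. By (\ref{ren}) it satisfies (\ref{transport}) with $f$
bounded in $L^2_tL^\beta_x$. The right side of the identity in Lemma
\ref{lem:flux} of the Appendix is then bounded, by (\ref{trace}) and
(\ref{vbound}). So is $\iint\chi\,\xi\dv u_n$. Letting $k\to\infty$, we obtain
$$
\iint\chi\,p_n\,\rho_n^{1/\alpha}\lesssim1\qquad\textrm{for }\
0\leq\chi\in C_c^\infty((0,T)\times\Omega)\ .
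$$
It follows that $\rho_n^\gamma\rightharpoonup\overline{\rho^\gamma}$ and
$\delta_n\rho_n^6\to0$ in $L^1_{loc}$. By Step 2, $(\rho,u)$ solves the momentum
equation with the pressure $\overline{\rho^\gamma}$.

\step{Step 4 (the effective viscous flux)}
Fix $k$. The function $T_k(\rho_n)$ satisfies (\ref{transport}) with
$$
f_{k,n}:=\big(T_k(\rho_n)-\rho_nT_k'(\rho_n)\big)\dv u_n\ .
$$
We may assume that $f_{k,n}\rightharpoonup f_k$ in $L^2_{t,x}$, and that
$T_k(\rho_n)\to\xi_k$ weakly in $L^\alpha$, uniformly on $[0,T]$. By compactness,
$\cA T_k(\rho_n)\to\cA\xi_k$ in $C([0,T]\times\overline\Omega)$, and both
$T_k(\rho_n)$ and $R_{ij}T_k(\rho_n)$ converge in $C([0,T];H^{-1}(\Omega))$. Hence
$(\xi_k,u,f_k)$ satisfies (\ref{transport}), and
$\cC[u_n,T_k(\rho_n)]\to\cC[u,\xi_k]$ in the sense of distributions.

Apply Lemma \ref{lem:flux} to $(\rho_n,u_n,p_n)$ with $\xi=T_k(\rho_n)$, and to
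$(\rho,u,\overline{\rho^\gamma})$ with $\xi=\xi_k$. Call the corresponding fields
$v_n,L_n$ and $v,L$. By (\ref{vbound}), $v_n\rightharpoonup v$ in
$L^2_tH^{s_1}_x$, so (\ref{pair}) applies. The $L_n$ are bounded in $L^1$ and
converge to $L$ as distributions, hence also as measures. So the right sides of the
identities converge. With $\nu:=\lambda+2\mu$, we conclude that almost everywhere
\begin{equation}\label{evf}
\overline{\rho^\gamma T_k(\rho)}-\overline{\rho^\gamma}\,\xi_k=\nu W_k\ ,\qquad
W_k:=\overline{T_k(\rho)\dv u}-\xi_k\dv u\ .
\end{equation}

\step{Step 5 (renormalization)}
The last two steps follow \cite{fnp}. We start from the inequality
$$
|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}\leq
(\rho_n^\gamma-\rho^\gamma)\big(T_k(\rho_n)-T_k(\rho)\big)\ .
$$
By (\ref{evf}), the right side converges weakly in $L^1_{loc}$ to
$$\nu W_k-(\overline{\rho^\gamma}-\rho^\gamma)(T_k(\rho)-\xi_k)\ .$$
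Both factors in the product are non-negative, by the convexity of $y^\gamma$ and
the concavity of $T_k$. Thus $W_k\geq0$. Let
$\omega_k:=\varlimsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}_{t,x}}$. Exhausting
$(0,T)\times\Omega$ by compact sets, and recalling that $T_k$ is bounded, we find
$$
\omega_k^{\gamma+1}\leq\nu\iint W_k
=\nu\lim_{n\to\infty}\iint\big(T_k(\rho_n)-T_k(\rho)\big)(\dv u_n-\dv u)
\lesssim\omega_k\ .
$$
So $\omega_k\lesssim1$, and $T_k(\rho)-\xi_k$ is bounded in $L^{\gamma+1}_{t,x}$. We
also have $\iint\rho_n\one_{\{\rho_n>k\}}\lesssim k^{1-\gamma}$. Since $\gamma+1>2$,
it follows that as $k\to\infty$,
\begin{equation}\label{kconv}
\xi_k\to\rho\ \textrm{ in }L^1_{t,x}\qquad\textrm{and}\qquad
T_k(\rho)-\xi_k\to0\ \textrm{ in }L^2_{t,x}\ .
\end{equation}

Let $B\in C^1$ be constant on $[M,\infty)$, and let
$\Sigma_k:=\{\xi_k\leq M\}\subset(0,T)\times\Omega$. We have
$|f_{k,n}|\leq T_k(\rho_n)\one_{\{\rho_n>k\}}|\dv u_n|$. The function
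$T_k(\rho_n)\one_{\{\rho_n>k\}}$ is $O(k^{1-\gamma})$ in $L^1$, and the upper limit
in $n$ of its norm in $L^{\gamma+1}(\Sigma_k)$ is $O(M+\omega_k)$. Interpolating to
$L^2$ shows that $\|f_k\|_{L^1(\Sigma_k)}\to0$, so $B'(\xi_k)f_k\to0$ in $L^1$. We
apply Proposition \ref{prop:dl} to $\xi_k$ and let $k\to\infty$, which gives
(\ref{ren}) for $(\rho,u)$. The same proposition, applied to $T_k(\rho)$ and
$T_k(\rho_n)$ with $k\to\infty$, shows that $\rho,\rho_n\in C([0,T];L^1)$.

\step{Step 6 (strong convergence of the density)}
Let $\Lambda_k(y):=y\int_1^yT_k(y')y'^{-2}\,dy'$, so that
$y\Lambda_k'-\Lambda_k=T_k$. This function equals $y\log y$ on $[0,k]$ and is affine
on $[3k,\infty)$. It may therefore be used in (\ref{ren}), after subtracting a
linear function and approximating near $y=0$. Integrating the equations for
$\Lambda_k(\rho_n)$ and $\Lambda_k(\rho)$ over $(0,t)\times\Omega$ gives
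$$
\lim_{n\to\infty}\int_\Omega\big(\Lambda_k(\rho_n)-\Lambda_k(\rho)\big)(t)
=-\int_0^t\!\!\int_\Omega W_k+\int_0^t\!\!\int_\Omega\big(T_k(\rho)-\xi_k\big)\dv u\ .
$$
Now let $k\to\infty$. We use $W_k\geq0$, (\ref{kconv}), the bound in $L^\gamma$, and
$|\Lambda_k(y)-y\log y|\leq\one_{\{y>k\}}\,y\log y$. The result is
$$
\varlimsup_{n\to\infty}\int_\Omega(\rho_n\log\rho_n)(t)\leq\int_\Omega(\rho\log\rho)(t)
\qquad\textrm{for all }t\in[0,T]\ .
$$
By strict convexity, $\rho_n(t)\to\rho(t)$ in $L^1(\Omega)$. Hence
$\overline{\rho^\gamma}=\rho^\gamma$, and $(\rho,u)$ is a finite energy weak
solution. \hfill$\Box$

\section{Other applications of the method}

Call a finite energy weak solution {\em admissible} if $\sup_{d>0}dN_1(d)<\infty$.
The solutions constructed above are admissible, and so is every solution with
bounded density. The same argument shows that this class is weakly stable.

\begin{thm}\label{thm:c}
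Let $6/5<\gamma\leq3/2$, and let $(\rho_n,u_n)$ be admissible solutions of
(\ref{ns}) on $(0,T)$. Suppose that their data converge in
$L^\gamma\times L^{2\gamma/(\gamma+1)}$ to data satisfying (\ref{data}), and that
their initial energies converge to $E_0$. Then there is an admissible solution
$(\rho,u)$ with the limiting data such that, along a subsequence,
$$
\rho_n\to\rho\ \textrm{ in }L^1_{t,x}\ ,\qquad
u_n\rightharpoonup u\ \textrm{ in }L^2_tH^1_x\ ,\qquad
\rho_nu_n\otimes u_n\to\rho u\otimes u\ \textrm{ in }\cD'\ .
$$
\end{thm}

\pf In Section \ref{sec:limit}, the term $\delta_n\rho_n^6$ served only to produce
the solutions and to verify the finiteness hypothesis of Theorem \ref{thm:b}. Both
are now assumed, so Steps 1--6 apply with $\delta_n=0$. \hfill$\Box$

\medskip
Theorem \ref{thm:b} assumes no relation between $S$ and $u$, and only a lower bound
for the pressure. It therefore applies also to temperature-dependent pressures and
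anisotropic stresses whenever its hypotheses hold. We have not settled the range
$1<\gamma\leq6/5$. There the gain $G(r)$ in (\ref{G}) no longer grows as $r\to0$,
and our argument does not exclude the profiles (\ref{profile}).

\appendix
\section{Appendix}

We first justify the identity behind the effective viscous flux. It is due to Lions
\cite{lions}. The point here is that (\ref{trace}) is enough to give it a meaning.

\begin{lemma}\label{lem:flux}
Let $(\rho,u)$ solve the momentum equation in (\ref{ns}) with $\rho^\gamma$ replaced
by some $p\in L^1_{loc}$. Assume that $u\in L^2(0,T;H^1_0(\Omega))$, that
$\rho(1+|u|^2)\in L^\infty_tL^1_x$, and that $(\rho,u)$ satisfies (\ref{trace}). Let
$\xi,f$ be as in Proposition \ref{prop:dl}, and let
$\chi\in C_c^\infty((0,T)\times\Omega)$. Then, with $\nu=\lambda+2\mu$,
$$
\iint\chi\,(p-\nu\dv u)\,\xi=-\iint\rho u\cdot v-\iint L\cdot\cA\xi\ ,
$$
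where $v:=\chi\,(\cA f+\cC[u,\xi])$ and
$$
L:=\rho u\,(\partial_t\chi+u\cdot\nabla\chi)+(p-\nu\dv u)\nabla\chi
-\mu\curl u\times\nabla\chi\ .
$$
Moreover, for almost every $t$,
\begin{equation}\label{vbound}
\|v\|_{H^{s_1}}\lesssim\|f\|_{L^\beta}+\|u\|_{H^1}\|\xi\|_{L^\alpha}\ ,\qquad
\|\cA\xi\|_{L^\infty}\lesssim\|\xi\|_{L^\alpha}\ .
\end{equation}
\end{lemma}

\pf Since $f$ and $\xi$ have bounded support, (\ref{vbound}) follows from
Proposition \ref{prop:comm}, the Calder\'on-Zygmund inequality and Sobolev's
embeddings. Write the viscous term as $\nu\nabla\dv u-\mu\curl\curl u$, and test the
equation with $\chi\cA\xi^\eta$. This is allowed, because the field is smooth in $x$
and its time derivative lies in $L^2_tC^1_x$. We have
$$
\dv\cA\xi^\eta=\xi^\eta\ ,\qquad\curl\cA\xi^\eta=0\ ,\qquad
(\partial_t+u\cdot\nabla)\cA\xi^\eta=\cA f_\eta+\cC[u,\xi^\eta]\ .
$$
So the identity holds with $(\xi^\eta,f_\eta)$ in place of $(\xi,f)$. As $\eta\to0$,
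$\xi^\eta$ and $\cA\xi^\eta$ converge boundedly almost everywhere. The corresponding
fields $v$ converge in $L^2_tH^{s_1}_x$, by (\ref{vbound}) and dominated convergence
in time. Inequality (\ref{trace}) then allows us to pass to the limit.
\hfill$\Box$

\medskip
For a convex function $\phi$ on $\R^3$, we write $\partial\phi$ for its
subdifferential, and set
$$
D_h\phi(x):=\phi(x+h)+\phi(x-h)-2\phi(x)\geq0\ .
$$
The derivatives $\partial_h^2\phi$ and $\Delta\phi$ are non-negative measures. All
constants from here on are absolute.

\begin{lemma}\label{lem:convex}
Let $\phi$ be convex on $\R^3$. For $h\neq0$,
\begin{equation}\label{point}
D_h\phi(x)\lesssim|h|^{-1}\,\Delta\phi\big(\overline B(x,2|h|)\big)\ .
\end{equation}
For $|h|=1$ and $R\geq1$,
\begin{equation}\label{tent}
\partial_h^2\phi\big(B(x,R-1)\big)\leq\int_{B(x,R)}D_h\phi
\leq\partial_h^2\phi\big(B(x,R+1)\big)\ .
\end{equation}
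\end{lemma}

\pf For (\ref{point}) we may mollify and subtract an affine function, so that $\phi$
is smooth, non-negative and zero at $x$. Since $\phi$ is subharmonic, Poisson's
formula bounds $\phi(x\pm h)$ by a constant times the mean of $\phi$ on
$\partial B(x,2|h|)$. On this sphere, convexity bounds $\phi$ by $2|h|$ times its
normal derivative. The divergence theorem now gives (\ref{point}). The inequalities
(\ref{tent}) follow from
$D_h\phi=\int_{-1}^1(1-|s|)\,\partial_h^2\phi(\cdot+sh)\,ds$. \hfill$\Box$

\medskip
We end with the construction of the test functions.

\medskip
\noindent\textbf{Proof of Lemma \ref{lem:weight}:}\quad
By the scaling $\psi\mapsto r^2\psi(\cdot/r)$ we may assume that $r=1$. Let
$Q(x):=|x|^2/2$ and $F:=\bigcup_{z\in Z}\overline B(z,1)$. For convex $\phi$, define
the continuous functions
$$
a[\phi]:=\max_{|h|=1}D_h\phi\ ,\qquad b[\phi]:=\min_{|h|=1}D_h\phi\ ,\qquad
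\Gamma[\phi]:=\frac{a[\phi]^2}{A^2}+\frac{a[\phi]\,b[\phi]}{AG}\ .
$$
Note that $\Gamma[\phi](x)$ cannot decrease if $\phi$ is increased while $\phi(x)$
is kept fixed.

\step{Step 1 (the maximal function)}
Let $\mathcal S$ be the set of convex $\phi\leq Q$ such that $\Gamma[\phi]\geq1$ on
$F$. Choose $R$ with $F\subset B(0,R-1)$. Let $\phi_0$ be the radial function which
equals $Q$ for $|x|\geq AR$ and has radial derivative $A\min\{|x|,R\}$ for
$|x|\leq AR$. It is convex, $\phi_0\leq Q$, and $a[\phi_0]=A$ on $F$. Thus
$\phi_0\in\mathcal S$.

From now on $\phi$ denotes the pointwise supremum of $\mathcal S$, and we write
$a,b,\Gamma$ for $a[\phi],b[\phi],\Gamma[\phi]$. The function $\phi$ is convex and
$\phi_0\leq\phi\leq Q$. Given $x\in F$, take $\phi_n\in\mathcal S$ with
$\phi_n(x)\to\phi(x)$. Then $D_h\phi_n(x)\leq D_h\phi(x)+o(1)$ uniformly in $h$, so
$\Gamma(x)\geq1$. Hence $\phi\in\mathcal S$.

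The set $U:=\{\phi<Q\}$ is open and bounded, and
$F_0:=\{x\in F\ |\ \Gamma(x)=1\}$ is compact. Since $b\leq a$ and $1\leq G\leq A$,
\begin{equation}\label{onF0}
\tfrac12\leq a\leq A\qquad\textrm{and}\qquad ab\leq AG\qquad\textrm{on }F_0\ .
\end{equation}

\step{Step 2 (a comparison principle)}
We claim that if $f$ is convex on $\R^3$ and $f\leq\phi$ on $F_0\cup U^c$, then
$f\leq\phi$ everywhere. For $\eta>0$, the set $K:=\{f-\eta\geq\phi\}$ is a compact
subset of $U\setminus F_0$. For $0<\kappa<1$ consider the convex function
$$
\tilde\phi:=(1-\kappa)\phi+\kappa\max\{\phi,f-\eta\}\geq\phi\ .
$$
It equals $\phi$ outside $K$, so $\Gamma[\tilde\phi]\geq\Gamma\geq1$ on
$F\setminus K$. The inequalities $\phi<Q$ on $K$ and $\Gamma>1$ on $F\cap K$ are
strict on compact sets, so they persist for $\tilde\phi$ when $\kappa$ is small.
Then $\tilde\phi\in\mathcal S$, which forces $\tilde\phi=\phi$. Thus
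$f-\eta\leq\phi$, and the claim follows.

This has two consequences. First, let $|h|=1$. We have $D_h\phi\leq A$ on $F_0$, and
$D_h\phi\leq D_hQ=1\leq A$ on $U^c$. The claim applied to
$f=\frac12(\phi(\cdot+h)+\phi(\cdot-h)-A)$ gives
\begin{equation}\label{cap}
D_h\phi\leq A\qquad\textrm{on }\R^3\ .
\end{equation}
Second, given $y$, let $x$ minimize $\phi(x)-x\cdot y$ over the closed set
$F_0\cup U^c$. The claim applied to an affine function shows that
$y\in\partial\phi(x)$. If $x\in U^c$, then $Q$ touches $\phi$ from above at $x$, and
so $y=x\notin U$. Therefore
\begin{equation}\label{cover}
U\subset\partial\phi(F_0)\ .
\end{equation}

\step{Step 3 (the volume of $U$)}
We show that
\begin{equation}\label{volU}
|U+B(0,6)|\lesssim A^2G\,\#Z=V\ .
\end{equation}
Cover $F_0$ by $O(\#Z)$ closed balls of diameter $1/2$. By (\ref{cover}) it suffices
to prove, for each such ball $B$ which meets $F_0$, that the set
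$\mathcal Y:=\partial\phi(F_0\cap B)$ satisfies $|\mathcal Y+B(0,6)|\lesssim A^2G$.

Let $x_0$ minimize $a$ on $F_0\cap B$, and put $a_0:=a(x_0)$ and $b_0:=AG/a_0$. By
(\ref{onF0}) we have $a_0\geq1/2$, $b_0\geq1$, $a_0^2b_0\leq A^2G$, and $b\leq b_0$
on $F_0\cap B$. Take $y_0\in\partial\phi(x_0)$. On $\overline B(x_0,1)$,
$$
0\leq\phi(x)-\phi(x_0)-y_0\cdot(x-x_0)\leq a_0\ .
$$
Since $B\subset\overline B(x_0,1/2)$, this implies
$\mathcal Y\subset\overline B(y_0,2a_0)$. If $a_0\leq b_0$, then
$|\mathcal Y+B(0,6)|\lesssim a_0^3\leq a_0^2b_0$, as required.

Suppose now that $b_0<a_0$. The function
$$
\phi^*(y):=\max_{|x-x_0|\leq2}\big\{(x-x_0)\cdot y-\phi(x)\big\}
$$
is convex and $2$-Lipschitz, so $\Delta\phi^*(\overline B(y_0,4a_0))\lesssim a_0^2$.
Let $y\in\partial\phi(x)$ with $x\in F_0\cap B$. The maximum defining $\phi^*(y)$ is
then attained at $x$. Choose a unit vector $h$ with $D_h\phi(x)\leq b_0$. Using
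$x\pm h$ as competitors for $\phi^*(y\pm b_0h)$, we find
$$
D_{b_0h}\phi^*(y)\geq2b_0-D_h\phi(x)\geq b_0\ .
$$
By (\ref{point}), $\Delta\phi^*(\overline B(y,2b_0))\gtrsim b_0^2$ for every
$y\in\mathcal Y$. A maximal $5b_0$-separated subset of $\mathcal Y$ therefore has
$O(a_0^2/b_0^2)$ points. As $b_0\geq1$, we obtain
$|\mathcal Y+B(0,6)|\lesssim a_0^2b_0$. This proves (\ref{volU}).

\step{Step 4 (mollification)}
Fix $0\leq\omega\in C_c^\infty(B(0,6))$ which has integral one and is positive on
$\overline B(0,5)$. Set $\psi:=(\phi-Q)*\omega$. Then $\psi\in C_c^\infty$,
$\psi\leq0$, and $H=D^2\phi*\omega\geq0$, which is property 1.

For $z\in Z$, let $x_z$ minimize $b$ on $\overline B(z,1)$, and put $a_z:=a(x_z)$
and $b_z:=b(x_z)$. Then (\ref{alt}) follows from $\Gamma(x_z)\geq1$. For
$x\in B(z,2)$ we have $H(x)\gtrsim D^2\phi(\overline B(z,3))$. Hence
$\tr H(x)\gtrsim a_z$ by (\ref{point}), and $h\cdot H(x)h\gtrsim b_z$ for every unit
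vector $h$ by (\ref{tent}) with $R=1$. This is property 3.

It remains to check property 2. By (\ref{volU}), the set $\Sigma:=\{\psi<0\}$ has
measure $\lesssim V$. By (\ref{cap}) and (\ref{tent}) with $R=7$, we have
$|H|\lesssim A$. Since $D^2\psi=0$ almost everywhere outside $\Sigma$ and
$\int\Delta\psi=0$, we also have $\int_\Sigma\tr H=3|\Sigma|$. Therefore
$$
\|D^2\psi\|_{L^2}^2\lesssim|\Sigma|+A\int_\Sigma\tr H\lesssim AV\ .
$$
Next, $\psi\leq0$ and $D^2\psi\geq-\mathrm{Id}$ give
$$
0\geq\psi\big(x+\nabla\psi(x)\big)\geq\psi(x)+\tfrac12|\nabla\psi(x)|^2\ .
$$
So $g:=\sqrt{-2\psi}$ satisfies $g\geq|\nabla\psi|$, and it is consequently
$1$-Lipschitz. It vanishes outside $\Sigma$, so
$\|\nabla g\|_{L^2}^2\leq|\Sigma|\lesssim V$. Finally, $B(x,g(x))\subset\Sigma$ for
every $x$, so $\|g\|_{L^\infty}^3\lesssim V$. \hfill$\Box$

\end{document}
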